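\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Av}{\mathbb E}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\Rej}{\mathrm{Rej}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\hh}{\mathsf h}
\newcommand{\pad}{{\diamond}}
\newcommand{\en}{{\triangleright}}
\newcommand{\lm}{{\vdash}}
\newcommand{\rmk}{{\dashv}}

\title{On computability of \cstar-tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}

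\begin{document}

\begin{abstract}
We show that no \cstar-completion of $C^*(\F_2)\odot C^*(\F_2)$ embeds into a \cstar-algebra with a computable presentation, even locally and up to complete isomorphism. In particular, $C^*(\F_2\times\F_2)$ has a c.e.\ presentation but no computable one, which answers a question of Goldbring and Sinclair. The obstruction lies in a single finite-dimensional subspace, on which the minimal and maximal matrix norms are computably inseparable with a constant gap. It follows that the minimal tensor product has no c.e.\ presentation and that neither of the minimal and maximal tensor products embeds locally into the other. We also obtain a dichotomy for tensor products of algebras with the local lifting property and a local undefinability theorem for both norms. The proof uses neither MIP$^*$=RE nor MIP$^{co}$=coRE.
\end{abstract}

\maketitle

\section{Introduction}

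Suppose that one can compute norms in two \cstar-algebras. Can one compute norms in their tensor product? The basic test case is $C^*(\F_n)$, $2\le n\le\infty$. Fritz, Netzer, and Thom \cite{FNT} gave an algorithm for the norm of a polynomial in its standard generators, and asked if there is one for
$$C^*(\F_2\times\F_2)=C^*(\F_2)\otimes_{\max}C^*(\F_2).$$
Goldbring and Sinclair \cite{GS} deduced from Lin's theorem MIP$^{co}$=coRE \cite{Lin} that there is not.

This is a statement about one tensor norm and one generating set. Uncomputability can be an accident of the generators: even $\mathbb C$ has a presentation that is not computable. Goldbring and Sinclair therefore asked whether $C^*(\F_n\times\F_n)$ has \emph{any} computable presentation \cite[Section 5.2]{GS}. One could also try a different tensor norm, pass to a larger algebra, or settle for an approximate model of each finite-dimensional subspace. We show that none of this helps.

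Say that a \cstar-algebra is \emph{locally computable} if, for some constant $K$, each of its finite-dimensional subspaces is completely $K$-isomorphic to a subspace of a \cstar-algebra with a computable presentation. The latter algebra may depend on the subspace, and no effectivity is required of the isomorphisms. This is a weak condition. Every exact \cstar-algebra satisfies it, as does every \cstar-algebra with the local lifting property (LLP).

\begin{theorem}
Let $2\le n\le\infty$ and let $\alpha$ be any \cstar-norm on $C^*(\F_n)\odot C^*(\F_n)$. Then $C^*(\F_n)\otimes_\alpha C^*(\F_n)$ is not locally computable. In particular, it does not embed into any \cstar-algebra with a computable presentation.
\end{theorem}

Thus $C^*(G)$ has no computable presentation whenever $G$ contains $\F_2\times\F_2$, for example when $G=\mathrm{SL}_n(\Z)$ with $n\ge4$. For the two extreme norms we can say more.

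\begin{corollary}
Let $2\le n\le\infty$.
\begin{enumerate}
\item An oracle computes a presentation of $C^*(\F_n\times\F_n)$ if and only if it computes the halting problem.
\item $C^*(\F_n)\otimes_{\min}C^*(\F_n)$ has no c.e.\ presentation, and does not embed into the full \cstar-algebra of any finitely presented group.
\item Neither of these two algebras embeds locally into the other as an operator space, with any constant.
\end{enumerate}
\end{corollary}

Combined with a theorem of Roydor \cite{RoyDay}, our result also gives a dichotomy.

\begin{corollary}
Let $A$ and $B$ be separable unital \cstar-algebras with the LLP and let $\alpha$ be a \cstar-norm on $A\odot B$. Then $A\otimes_\alpha B$ is locally computable if and only if $A$ or $B$ is nuclear.
\end{corollary}

The statements MIP$^*$=RE \cite{MIP} and MIP$^{co}$=coRE are not directly suited to these problems. An arbitrary presentation gives access only to fixed approximations of the standard generators. These are useless for evaluating larger and larger nonlocal games, in which the errors are amplified without bound. One needs the number of unitaries, the degree, and the gap to stay fixed, with the whole input carried by matrix coefficients. This is what we prove.

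To state the result, let $\Acc$ and $\Rej$ be the sets of those $k$ for which the $k^{\text{th}}$ program, on input $k$, halts with output $1$ and $0$ respectively. No computable set contains $\Acc$ and misses $\Rej$. Let $u_1,\dots,u_d$ and $v_1,\dots,v_d$ be the free generators of the two factors of $C^*(\F_d)\odot C^*(\F_d)$, and put $u_0=v_0=1$.

\begin{theorem}
There are $d\in\mathbb N$, a rational $c<1$, and a computable sequence
$$T_k=\sum_{i,j=0}^d c_{k,i,j}\otimes u_iv_j,$$
where the $c_{k,i,j}$ are rational matrices of uniformly bounded norm, such that:
\begin{enumerate}
\item if $k\in\Acc$, then $\|T_k\|_{\min}=1$;
\item if $k\notin\Rej$, then $\|T_k\|_{\max}=1$;
\item if $k\in\Rej$, then $\|T_k\|_{\max}\le c$.
\end{enumerate}
\end{theorem}

This theorem also bears on definability. It was shown in \cite{GS} that no \emph{effective} sequence of universal formulae approximates the maximal tensor norm in $C^*(\F_n)$. Corollary \ref{definability} removes the effectivity hypothesis and allows parameters.

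The closest structural results concern lifting. Ioana \cite{Ioana}, Roydor \cite{RoyLLP}, and Ma \cite{Ma} recently proved that $C^*(\F_2\times\F_2)$ fails the LLP. Roydor extended this to all tensor products of two separable unital nonnuclear algebras \cite{RoyDay}. Obstructions to local embeddability into $C^*(\F_\infty)$ were found by Junge and Pisier \cite{JP} for $B(\ell^2)$ and by Roydor \cite{RoyLoc} for $C^*(\mathrm{SL}_3(\Z))$ and related algebras. The LLP implies local embeddability into $C^*(\F_\infty)$, which implies local computability. For tensor products of free group algebras, our first theorem therefore rules out all three.

The proof encodes a Turing machine in a finitely presented group $\Gamma$ of Steinberg type. The input $k$ is encoded in a finite $\Gamma$-module, and the coefficients of $T_k$ come from the permutation matrices of this module. The gap is uniform because $\Gamma$ has property (T) and its approximate tracial representations can be corrected to exact ones.

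Several ingredients are borrowed. The group is modeled on the Kac--Moody--Steinberg groups of Ershov and Jaikin-Zapirain \cite{EJ}, whose angle estimate we use. The correction argument follows the local-to-global philosophy of Garland \cite{Garland} and Evra and Kaufman \cite{EK}. The use of derivations whose length is independent of the field comes from Kaufman and Oppenheim \cite{KO}. Turning word problems into questions about commuting operators goes back to Slofstra \cite{Slofstra}. Proofs of MIP$^*$=RE without recursive compression have also just appeared \cite{NoComp,LIN}. We regard the correction theorem as a tool and claim no priority for it, but we prove it in full.

\section{Preliminaries}

\subsection{Presentations and operator spaces}

We follow the terminology of \cite{GS}. A \textbf{presentation} of a separable \cstar-algebra is a choice of generating sequence. Its \textbf{generated points} are the $*$-polynomials in the generators with coefficients in $\mathbb Q(i)$. The presentation is \textbf{c.e.}\ if norms of generated points can be approximated effectively from above, \textbf{lower c.e.}\ if they can be approximated effectively from below, and \textbf{computable} if both hold.

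The standard presentation of $C^*(G)$ is c.e.\ when $G$ is finitely presented, and computable when $G=\F_n$ \cite{FNT}. Through the usual embedding of $\F_\infty$ in $\F_2$, these facts also apply to $\F_\infty\times\F_\infty$ and $\F_\infty$ respectively. The standard presentation of $C^*(\F_n)\otimes_{\min}C^*(\F_n)$ is lower c.e., since $C^*(\F_n)$ is residually finite-dimensional and one can search through finite-dimensional representations.

Each of these properties passes to matrices of generated points, uniformly in the size of the matrix. Indeed, if $x$ is an $m\times m$ matrix and $z=(x^*x)^j$, then
\begin{equation}\label{matrixnorm}
\max_i\|z_{ii}\|\le\|x\|^{2j}\le m\max_i\|z_{ii}\|.
\end{equation}
The same holds relative to an oracle. Rectangular matrices are padded with zeros when necessary.

A \textbf{$K$-embedding} of operator spaces is a linear map $\phi$ with $\|x\|\le\|\phi(x)\|\le K\|x\|$ at every matrix level. We say that $A$ \textbf{embeds locally into $B$ with constant $K$} if every finite-dimensional subspace of $A$ has a $K$-embedding into $B$. If this holds for all $K>1$, we say that $B$ \textbf{contains $A$ locally}.

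\subsection{Tracial estimates}

Let $(N,\tau)$ be a tracial von Neumann algebra. Let $M_\infty(N)$ be the algebra of infinite matrices over $N$ with finitely many nonzero entries, with the unnormalized trace and its $2$-norm. Throughout this subsection and Section 4, operators are right $N$-linear maps between submodules of finite sums of copies of $L^2(N)$. They are thus rectangular matrices over $N$, and they have $2$-norms.

If $H$ is such a module and $G$ is a finite group, we form $L^2(G;H)$ using the uniform probability measure, and write $(\rho(g)\eta)(x)=\eta(xg)$. The operator $(A\eta)(g)=\Av_xK(g,x)\eta(x)$ with kernel $K$ satisfies
$$\|A\|_2^2=\Av_{g,x}\|K(g,x)\|_2^2.$$

A \textbf{representation} of a group in $M_\infty(N)$ or $N\bar\otimes B(\ell^2)$ means a homomorphism into the unitary group of a corner. We will use the following way of \textbf{transporting} operators to $M_\infty(N)$. Let $h\in M_\infty(N)$ be a projection and let $\iota$ be an isometry from its range into another module. Put $V=\iota^*\oplus(1-\iota\iota^*)$, with the second summand placed in unused coordinates. Then $V$ is an isometry, and conjugation by $V$ sends $\iota x\iota^*$ to $x$ for all $x\in hM_\infty(N)h$.

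Write $\chi_t$ for the indicator function of $(t,\infty)$. For $x\ge0$ and $t>0$, set $f_t(x)=\chi_t(\sqrt x)$ and $g_t(x)=x^{-1/2}f_t(x)$, with $g_t(0)=0$.

\begin{lemma}\label{spectral}
Let $A,B$ be self-adjoint contractions in a matrix algebra over $N$.
\begin{enumerate}
\item If $B$ has spectrum in $\{-1,0,1\}$ and $t\in[1/3,2/3]$, then $\|\chi_t(A)-\chi_t(B)\|_2\le3\|A-B\|_2$.
\item If $A,B\ge0$ and $P$ is a projection, then for a universal constant $C$,
$$\int_{1/3}^{2/3}\|f_t(A)-f_t(B)\|_2^2\,dt\le C\|A-B\|_2\big(\|A-B\|_2+\|A-P\|_2\big).$$
The same holds with $g_t$ in place of $f_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the joint distribution of Connes \cite{Connes}. This is the measure $\nu$ with $\nu(X\times Y)=\tau(1_X(A)1_Y(B))$, and it satisfies $\|f(A)-f(B)\|_2^2=\int|f(x)-f(y)|^2\,d\nu$. Item (1) follows from the corresponding scalar inequality.

For (2), the integral in $t$ of $|f_t(x)-f_t(y)|^2$, or of $|g_t(x)-g_t(y)|^2$, is at most $C|x-y|$. It is at most $C|x-y|^2$ unless the interval between $x$ and $y$ meets $[1/9,4/9]$. It is therefore always at most
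$$C|x-y|^2+C|x-y|\operatorname{dist}(x,\{0,1\}).$$
The joint distribution of $A$ and $P$ shows that $\|\operatorname{dist}(A,\{0,1\})\|_2\le\|A-P\|_2$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

By polar decomposition, a contraction $x$ in a finite corner with unit $h$ is within $\|h-x^*x\|_2$ of a unitary of that corner. We also need the theorem of Gowers and Hatami \cite{GH}, in the tracial form of \cite{DOT}.

\begin{lemma}\label{GH}
Let $G$ be a finite group and let $u$ map $G$ into the unitary group of a corner of $M_\infty(N)$. Suppose that $\|u(g)u(g')-u(gg')\|_2\le\delta$ for all $g,g'$. Then there is a representation $\pi$ of $G$ in $M_\infty(N)$ with $\|\pi(g)-u(g)\|_2\le7\delta$ for all $g$.
\end{lemma}

\begin{proof}
The isometry $(\iota\xi)(x)=u(x)\xi$ satisfies $\|\rho(g)\iota-\iota u(g)\|_2\le\delta$. Hence $Z=\Av_g\rho(g)\iota\iota^*\rho(g)^*$ is within $2\delta$ of $\iota\iota^*$. The projection $P=\chi_{1/2}(Z)$ commutes with $\rho$ and is within $6\delta$ of $\iota\iota^*$. Transport $g\mapsto\rho(g)P$ to $M_\infty(N)$.
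\end{proof}

The next fact lets us pass from states to traces. It follows from \cite[Lemma 1.2 and Proposition 1.3]{MS} and the Powers--St\o rmer inequality. The algebra $\widetilde M$ is the core of $M$, and $e_\varphi$ is obtained by applying $\chi_1$ to the density of $\varphi$ in Haagerup's $L^1(M)$.

\begin{fact}\label{core}
Every von Neumann algebra $M$ is contained in a von Neumann algebra $\widetilde M$ with a faithful normal semifinite trace $\tau$, in which there are projections $e_\varphi$, $\varphi\in M_*^+$, with the following properties. For $x\in M$ and unitary $u\in M$, we have $\tau(xe_\varphi)=\varphi(x)$ and $e_{u\varphi u^*}=ue_\varphi u^*$. Moreover,
$$\|e_\varphi-e_\psi\|_2^2\le\|\varphi-\psi\|^{1/2}\big(\|\varphi\|^{1/2}+\|\psi\|^{1/2}\big).$$
\end{fact}

\section{A group built from a Turing machine}

\subsection{The monoid}

Fix a deterministic Turing machine with a one-sided tape that never moves off the left end. We choose it so that, on input $1^k$, it halts in a state $q_{\rm acc}$ if $k\in\Acc$, halts in a state $q_{\rm rej}$ if $k\in\Rej$, and runs forever otherwise. Write configurations as words $uqv\en$, where $q$ is a state, $u,v$ are words in the tape symbols, and $\en$ is an end marker. The initial configuration is $q_0w_k$, where $w_k=1^k\en$.

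The machine is given by finitely many rules $r\colon\ell_r\to\ell_r'$ of the forms
$$qs\to s'q',\qquad s''qs\to q's''s',\qquad q\en\to q\,\square\,\en,$$
where $\square$ is the blank and $q$ is not a halting state. At most one rule applies to any configuration. As in Bennett's reversible simulation \cite{Bennett}, we record the rules that have been used, by means of a \textbf{history letter} $\hh_r$ for each rule.

Let $\Sigma_0$ consist of the tape symbols, $\en$, the states, and the history letters. Let $\Sigma=\Sigma_0\cup\{\pad,\lm,\rmk\}$. Let $S$ be the monoid with zero generated by $\Sigma$, subject to $q_{\rm rej}=0$ and
\begin{equation}\label{monoid}
\ell_r\pad^{j_r}=\hh_r\ell_r',\qquad s\hh_r=\hh_rs,\qquad \pad\sigma=\sigma\pad.
\end{equation}
Here $s$ is a tape symbol, $\sigma\in\Sigma_0$, and $j_r\in\{1,2\}$ makes the two sides equally long. All the words in \eqref{monoid} have length at most $4$.

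By an \textbf{$S$-set} we mean a set on which $S$ acts on the right by partial maps, with undefined values written as $0$. Let $B_k$ consist of the suffixes of $w_k$, including the empty one, and one more element $f$. A letter of $\Sigma_0$ acts on a suffix that begins with it by deleting that first letter. The letter $\pad$ fixes every suffix, and $\rmk$ sends the empty suffix to $f$. All other products are $0$. States and history letters act as $0$, so $B_k$ is an $S$-set for every $k$. It is finite and computable from $k$.

\begin{lemma}\label{machine}
\
\begin{enumerate}
\item If $k\in\Rej$, then $q_0w_k\pad^L=0$ in $S$ for all large $L$.
\item If $k\notin\Rej$, there are an $S$-set $Y_k\supseteq B_k$ and an element $y\in Y_k\setminus B_k$ such that $y\cdot\lm q_0=w_k$, the letter $\lm$ kills every element other than $y$, and $y$ is not in the range of any letter. If $k\in\Acc$, then $Y_k$ is finite.
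\end{enumerate}
\end{lemma}

\begin{proof}
For (1), follow the computation until $q_{\rm rej}$ appears. Before each step, bring in copies of $\pad$ from the right. After each step, move the new history letter to the left of all tape symbols.

For (2), let $c_0,c_1,\dots$ be the configurations on input $k$, and let $r_j$ be the rule leading from $c_{j-1}$ to $c_j$. Let $\mathcal L$ be the set of all words obtained from some $c_j$ by inserting $\hh_{r_1},\dots,\hh_{r_j}$, in this order, anywhere to the left of the state.

We claim that $\mathcal L$ is closed under the relations \eqref{monoid} with $\pad$ erased, applied in either direction. This is clear for the commutation relations. If a word coming from $c_j$ contains $\ell_r$, then $r=r_{j+1}$ by determinism, and the replacement gives a word coming from $c_{j+1}$. If it contains $\hh_r\ell_r'$, then this $\hh_r$ is its last history letter. Thus $r=r_j$, and the replacement gives a word coming from $c_{j-1}$.

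Let $Y_k$ consist of $y$, $f$, and the nonempty sets of the form $u^{-1}\mathcal L=\{v:uv\in\mathcal L\}$. On these sets, $\sigma\in\Sigma_0$ acts by $X\mapsto\sigma^{-1}X$, the letter $\pad$ acts trivially, and $\rmk$ sends those containing the empty word to $f$. Put $y\cdot\lm=\mathcal L$. The empty set and all other products are $0$. The relations \eqref{monoid} hold by the claim, and $q_{\rm rej}$ acts as $0$ because it does not occur in $\mathcal L$.

The only word of $\mathcal L$ beginning with $q_0$ is $q_0w_k$, so $y\cdot\lm q_0=\{w_k\}$. Identifying a suffix $v$ with $\{v\}$ embeds $B_k$ in $Y_k$. If the machine halts, then $\mathcal L$, and hence $Y_k$, is finite.
\end{proof}

\subsection{Steinberg relations}

Put $I=\Z/28\Z$. A \textbf{root} is a pair $\alpha=(i,w)$, where $i\in I$ and $w$ is a word in $\Sigma$ whose length is not divisible by $28$. We think of it as a labeled path around a cycle. It has length $|\alpha|=|w|$, starts at $\alpha^-=i$, ends at $\alpha^+=i+|w|$, and \textbf{occupies} the positions $i,\dots,i+|w|-1$.

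Roots $\alpha,\beta$ are \textbf{independent} if $\alpha^+\ne\beta^-$ and $\beta^+\ne\alpha^-$. They are \textbf{composable} if $\alpha^+=\beta^-$ and $\beta^+\ne\alpha^-$, in which case the concatenation $\alpha\beta$ is a root. Let $R$ be a commutative unital ring and write $[x,y]=xyx^{-1}y^{-1}$. We consider these relations among symbols $x_\alpha(c)$, $c\in R$:
\begin{itemize}
\item[(R1)] $x_\alpha(c)x_\alpha(c')=x_\alpha(c+c')$;
\item[(R2)] $[x_\alpha(c),x_\beta(c')]=1$ if $\alpha,\beta$ are independent;
\item[(R3)] $[x_\alpha(c),x_\beta(c')]=x_{\alpha\beta}(cc')$ if $\alpha,\beta$ are composable;
\item[(R4)] $x_{(i,w)}(c)=x_{(i,w')}(c)$ if $w,w'$ differ by one application of \eqref{monoid}, and $x_{(i,w)}(c)=1$ if $w$ contains $q_{\rm rej}$.
\end{itemize}

\begin{defn}
The group $\Gamma(R)$ has generators $x_\alpha(c)$ with $|\alpha|\le6$. Its defining relations are those instances of (R1)--(R4) that involve only these generators.
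\end{defn}

The next lemma is a graded analog of the finite presentation of Steinberg groups by Krsti\'c and McCool \cite{KM}.

\begin{lemma}\label{steinberg}
One can define $x_\alpha(c)\in\Gamma(R)$ for all roots $\alpha$ so that all instances of (R1)--(R4) hold.
\end{lemma}

\begin{proof}
Let $m\ge7$, and suppose that this has been done for roots of length less than $m$. A \emph{cut} of a root $\gamma$ of length $m$ is a factorization $\gamma=\alpha\beta$ into two roots. Its \emph{vertex} is $\alpha^+$. The first six interior points of $\gamma$ give at least five cuts, with distinct vertices. We show that $[x_\alpha(c),x_\beta(c')]$ depends only on $\gamma$ and $cc'$.

Two cuts with distinct vertices give a factorization $\gamma=\alpha_1\alpha_2\alpha_3$ whose four endpoints are distinct. Put $y_j=x_{\alpha_j}(c_j)$ and
$$u=[y_1,y_2]=x_{\alpha_1\alpha_2}(c_1c_2),\qquad v=[y_2,y_3]=x_{\alpha_2\alpha_3}(c_2c_3).$$
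By (R2), $y_1$ commutes with $y_3$, and $v$ commutes with $u$ and $y_3$. Hence $y_1vy_1^{-1}=[uy_2,y_3]=[u,y_3]v$, that is,
$$[x_{\alpha_1}(c_1),x_{\alpha_2\alpha_3}(c_2c_3)]=[x_{\alpha_1\alpha_2}(c_1c_2),x_{\alpha_3}(c_3)].$$
Taking $c_2=1$ shows that the two cuts agree. Taking $c_3=1$ shows that only the product of the coefficients matters. Two cuts with the same vertex can be compared through a third. This defines $x_\gamma(c)$ and gives (R3).

Suppose that $\gamma'$ is independent of $\gamma$. Cut $\gamma$ at a vertex different from both endpoints of $\gamma'$. Both pieces are then independent of $\gamma'$. This proves (R2), first for $|\gamma'|<m$ and then for $|\gamma'|=m$.

If $\gamma=\alpha\beta$ is a cut, then $\gamma$ is independent of $\alpha$ and of itself. Expanding $[x_\alpha(c)x_\alpha(c'),x_\beta(1)]$ therefore gives (R1). For (R4), the subword in question has at most three interior points. Cut $\gamma$ elsewhere and apply (R4) to the piece that contains it.
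\end{proof}

Let $R[S]$ be the monoid ring, with the zero of $S$ identified with $0$. The relations hold for elementary matrices, so there is a homomorphism
\begin{equation}\label{matrices}
\Gamma(R)\to\mathrm{GL}_{28}(R[S]),\qquad x_{(i,w)}(c)\mapsto1+cw\,e_{i,i+|w|}.
\end{equation}

\subsection{Finite subgroups}

Let $p$ be a prime and put $\Gamma=\Gamma(\Z/p\Z)$, a finitely presented group. \emph{Until the end of Section 4, $C$ denotes a constant that depends only on the machine, and in particular not on $p$.} Its value may change from line to line.

For $j\in I$, let $X_j$ be the elementary abelian $p$-group generated by the elements $x_{(j,\sigma)}(c)$ with $\sigma\in\Sigma$. For $J\subseteq I$, let $G_J$ be generated by the $X_j$ with $j\in J$. By (R3), $G_J$ contains $x_\alpha(c)$ whenever $\alpha$ occupies only positions in $J$. By (R2), $X_i$ and $X_j$ commute unless $i-j=\pm1$. Thus, for $J\ne I$, the group $G_J$ is the product of the commuting subgroups attached to the maximal arcs of $J$.

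The \textbf{area} of a word that is trivial in $\Gamma$ is the least number of conjugates of defining relators and their inverses whose product is that word.

\begin{lemma}\label{area}
For proper subsets $J,J'\subset I$, the group $G_J$ is finite and $G_J\cap G_{J'}=G_{J\cap J'}$. Moreover, each $g\in\bigcup_{J\ne I}G_J$ is represented by a word $\omega(g)$ such that the following words have area at most $C$:
\begin{enumerate}
\item $\omega(g)\omega(g')\omega(gg')^{-1}$, for $g,g'\in G_J$ and $J\neq I$;
\item $\omega(s)s^{-1}$, for each generator $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $i\in I$ and each nonzero element of $S$ of length between $1$ and $27$, choose one root $(i,w)$ representing it. List these finitely many roots in order of increasing length.

We work over an arbitrary ring $R$. Two roots lying in a proper subset $J$ are either independent or composable in some order, and in the latter case their concatenation lies in $J$. Collecting terms by length, we can write each element of $G_J$ as an ordered product $\prod_\alpha x_\alpha(c_\alpha)$ over the list, with $c_\alpha=0$ unless $\alpha$ lies in $J$. The coefficients of such a product are determined by its image under \eqref{matrices}: read off the terms of least positive degree, cancel the corresponding factors, and repeat. This proves the first two assertions.

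Write each $x_\alpha(c)$ in this normal form as an iterated commutator of generators of length one, with coefficients $c,1,\dots,1$. This defines $\omega(g)$. Now fix $J$ and let $R$ be a polynomial ring over $\Z$. Let $g,g'$ be the elements whose coefficients at roots lying in $J$ are independent indeterminates. The word in (1) is trivial in $\Gamma(R)$, so it has finite area. Any homomorphism $R\to\Z/p\Z$ sends generators to generators and relators to relators, so this area bounds that of every instance of (1) for $J$, for every $p$. There are finitely many $J$. The same argument proves (2).
\end{proof}

The following estimates are essentially those of \cite{EJ}. Given a unitary representation of a group containing $G_J$, let $E_J$ denote the projection onto the $G_J$-invariant vectors.

\begin{lemma}\label{angle}
Suppose that $p\ge54^2$. Then $\Gamma$ has property (T). In every unitary representation of $G_{J\cup J'}$,
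$$\|E_JE_{J'}-E_{J\cup J'}\|\le Cp^{-1/2}.$$
\end{lemma}

\begin{proof}
Write $E_j=E_{\{j\}}$. We first check that $\|E_iE_j-E_{\{i,j\}}\|\le p^{-1/2}$. It suffices to treat an irreducible representation of the finite group $G_{\{i,j\}}$. Commutators in this group are central, so they define a bicharacter on $X_i\times X_j$. If it is trivial, then $E_i$ and $E_j$ commute. Otherwise the annihilator of $X_i$ has index at least $p$ in $X_j$, and $E_ixE_i=0$ for $x\in X_j$ outside it. Thus $\|E_iE_jE_i\|\le1/p$, as required.

Put $q_j=1-E_j$. By the description of pairs of projections, $q_iq_j+q_jq_i\ge-p^{-1/2}(q_i+q_j)$. Hence $\Delta_J=\sum_{j\in J}q_j$ satisfies
$$\Delta_J^2\ge(1-27p^{-1/2})\Delta_J\ge\tfrac12\Delta_J.$$
For $J=I$, this gives property (T).

Let $\Pi$ be a product of at most $56$ of the projections $E_j$, $j\in J$, in which each one occurs. Since $\|E_iE_j-E_jE_i\|\le2p^{-1/2}$, we have $\|\Delta_J\Pi\|\le Cp^{-1/2}$. As $E_J\Pi=E_J$, the spectral gap gives $\|\Pi-E_J\|\le Cp^{-1/2}$. Apply this to $J$, $J'$, and $J\cup J'$.
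\end{proof}

\section{Correcting approximate representations}

A \textbf{$\delta$-representation} of $\Gamma$ assigns to each generator $s$ a unitary $u_s$ in a corner $hM_\infty(N)h$, in such a way that every defining relator evaluates to within $\delta$ of $h$ in $2$-norm. We write $A\approx_\varepsilon B$ to mean $\|A-B\|_2\le C\varepsilon$.

\begin{thm}\label{stable}
If $p$ is large enough, then for every tracial von Neumann algebra $N$ and every $\delta$-representation $u$ in $M_\infty(N)$, there is a representation $\pi$ of $\Gamma$ in $N\bar\otimes B(\ell^2)$ with $\pi(s)\approx_\delta u_s$ for all generators $s$.
\end{thm}

The theorem follows by iterating the next proposition. For large $p$, each step at least halves the error, so the generators form bounded Cauchy sequences in $2$-norm. Their limits are unitaries of a common corner and satisfy the relations exactly.

\begin{prop}\label{improve}
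Suppose that $p\ge54^2$. For every $\delta$-representation $u$, there is a $Cp^{-1/4}\delta$-representation $u'$ with $u'_s\approx_\delta u_s$ for all generators $s$.
\end{prop}

\begin{proof}
Put $\varepsilon=p^{-1/4}\delta$. Call $J\subseteq I$ \textbf{separated} if it contains $0$ and $14$ and omits a point of each of $\{1,\dots,13\}$ and $\{15,\dots,27\}$. Separated sets are closed under intersection, and the smallest one is $J_0=\{0,14\}$. The roots in a defining relator occupy at most $12$ positions, so they lie in a common separated set. We will construct exact representations of the groups $G_J$, for $J$ separated, that are compatible up to $C\varepsilon$.

\smallskip
\emph{Step 1: a convolution kernel.} Let $u(g)$ be the value of the word $\omega(g)$. By Lemma \ref{area}, $u(s)\approx_\delta u_s$, and $u(g)u(g')\approx_\delta u(gg')$ on each $G_J$ with $J\ne I$. By Lemma \ref{GH}, there are representations $\pi_J$ of these groups with $\pi_J(g)\approx_\delta u(g)$. Let $H$ be a finite sum of copies of $L^2(N)$ on which all of them and $u$ act. Write $\pi'=\pi_{I\setminus\{0\}}$ and $\pi''=\pi_{I\setminus\{14\}}$.

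The contraction $T=\Av_{g\in G_{I\setminus J_0}}\pi'(g)\pi''(g)^*$ intertwines $\pi''$ with $\pi'$ on the intersection of their domains, and $T\approx_\delta h$. Hence
$$\kappa(kl)=\pi'(k)T\pi''(l)\qquad(k\in G_{I\setminus\{0\}},\ l\in G_{I\setminus\{14\}})$$
is well defined. If $J$ is separated, then $0$ and $14$ lie in different arcs of $J$, so $G_J=G_{J\setminus\{0\}}G_{J\setminus\{14\}}$. Thus $\kappa$ is defined on $G_J$, and there $\kappa(g)\approx_\delta\pi_J(g)$.

Define a contraction $M_J$ on $L^2(G_J;H)$ by
$$(M_J\eta)(g)=\Av_{x\in G_J}\kappa(gx^{-1})\eta(x).$$
The same formula with $\pi_J$ in place of $\kappa$ defines a projection $P_J$. Both commute with $\rho(G_J)$, and $M_J\approx_\delta P_J$. Put $Z_J=M_J^*M_J$. The operator $M_J$ vanishes on the orthogonal complement of
$$\mathcal H_J=\{\eta:\eta(lx)=\pi''(l)\eta(x)\text{ for all }l\in G_{J\setminus\{14\}},\ x\in G_J\}.$$
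For a threshold $t\in[1/3,2/3]$, to be chosen below, put
$$Q_J=\chi_t\begin{pmatrix}0&M_J\\M_J^*&0\end{pmatrix}.$$
This is a projection on $L^2(G_J;H\oplus H)$ that commutes with $\rho(G_J)$.

\smallskip
\emph{Step 2: removing one position.} Let $J$ be separated and let $J'=J\setminus\{i\}$, where $i\in J\setminus J_0$. Write $\res$ for restriction of functions from $G_J$ to $G_{J'}$. We claim that, for a suitable $t$ independent of $J$ and $i$, there is a contraction $W=Q_{J'}WQ_J$ that intertwines $\rho(G_{J'})$ and satisfies
\begin{equation}\label{W}
W^*W\approx_\varepsilon Q_J,\qquad WW^*\approx_\varepsilon Q_{J'},\qquad W\approx_\varepsilon\res Q_J.
\end{equation}

We may assume that $i$ is not in the arc of $J$ containing $14$. Otherwise, exchange the roles of $0$ and $14$, of $M_J$ and $M_J^*$, and of the two copies of $H$. Then $G_J=G_{J\setminus\{14\}}G_{J'}$, so restriction is a unitary $U\colon\mathcal H_J\to\mathcal H_{J'}$. For $\eta\in\mathcal H_J$, the expression $\kappa(gx^{-1})\eta(x)$ is unchanged when $x$ is multiplied on the left by an element of $G_{J\setminus\{14\}}$. It may therefore be averaged over $G_{J'}$ instead of $G_J$, and so
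\begin{equation}\label{resM}
\res M_J=M_{J'}U\quad\text{on }\mathcal H_J.
\end{equation}

Put $Z'=U^*Z_{J'}U$, extended by zero to $L^2(G_J;H)$. Define $m\colon L^2(G_J;H)\to H$ by $m\eta=(M_J\eta)(1)$. Then $(M_J\eta)(g)=m\rho(g)\eta$. Consider the unitary representation $\Ad\rho$ of $G_J$ on operators, with the $2$-norm. In this representation, \eqref{resM} gives
$$Z_J=E_J(m^*m),\qquad Z'=E_{J'}(m^*m).$$
For $k\in G_{J\setminus\{0\}}$ we have $m\rho(k)=\pi'(k)m$, so $m^*m$ is fixed by $E_{J\setminus\{0\}}$. Also $m^*m\approx_\delta P_J$, because its kernel is $\kappa(g^{-1})^*\kappa(x^{-1})$. Since $P_J$ is $G_J$-invariant, Lemma \ref{angle} yields
$$\|Z'-Z_J\|_2=\|(E_{J'}E_{J\setminus\{0\}}-E_J)(m^*m-P_J)\|_2\le Cp^{-1/2}\delta.$$
We also have $Z_J\approx_\delta P_J$. Sum the inequalities of Lemma \ref{spectral}(2) over the boundedly many pairs $(J,i)$. We obtain a single $t$ for which, in every case,
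\begin{equation}\label{fg}
f_t(Z')\approx_\varepsilon f_t(Z_J),\qquad g_t(Z')\approx_\varepsilon g_t(Z_J).
\end{equation}

By polar decomposition, the operator
$$V_J=\frac1{\sqrt2}\begin{pmatrix}M_Jg_t(Z_J)\\f_t(Z_J)\end{pmatrix}\colon\mathcal H_J\to L^2(G_J;H\oplus H)$$
satisfies $V_J^*V_J=f_t(Z_J)$ and $V_JV_J^*=Q_J$. By \eqref{resM} and \eqref{fg}, we have $\res V_J\approx_\varepsilon V_{J'}U$. It follows from this and \eqref{fg} that $W=V_{J'}UV_J^*$ satisfies \eqref{W}.

\smallskip
\emph{Step 3: removing several positions.} For separated sets $J'\subseteq J$, remove the points of $J\setminus J'$ one at a time, in any order. Let $W_{J,J'}$ be the product of the resulting contractions, with $W_{J,J}=Q_J$. The first two estimates in \eqref{W} clearly persist.

So does the third, for the following reason. Suppose that an operator $A$ with values in $L^2(G;H\oplus H)$ intertwines a unitary representation of $G$ with $\rho$. Then the operators $\xi\mapsto(A\xi)(g)$, $g\in G$, all have the same $2$-norm. Hence composing $A$ with restriction to a subgroup does not change its $2$-norm. If $J_1$ is the first set after $J$ in the chain, this applies to $A=\res Q_J-W_{J,J_1}$ and $G=G_{J_1}$. The third estimate follows by induction.

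In particular, up to $C\varepsilon$, the operator $W_{J,J'}$ does not depend on the order of removal. Writing $W_J=W_{J,J_0}$, we get $W_J\approx_\varepsilon W_{J'}W_{J,J'}$.

\smallskip
\emph{Step 4: the new generators.} For $g\in G_J$, put $\psi_J(g)=W_J\rho(g)W_J^*$, a contraction in the corner with unit $Q_{J_0}$. By Step 3,
$$\psi_J(g)\psi_J(g')\approx_\varepsilon\psi_J(gg'),\qquad\psi_J(1)\approx_\varepsilon Q_{J_0},$$
and $\psi_J(g)\approx_\varepsilon\psi_{J'}(g)$ whenever $J'\subseteq J$ is separated and $g\in G_{J'}$.

For each generator $s$, choose a separated set $J(s)$ containing the positions of its root. Choose a unitary $u_s'$ of the corner with $u'_s\approx_\varepsilon\psi_{J(s)}(s)$. Passing through $J\cap J(s)$, we see that $u'_s\approx_\varepsilon\psi_J(s)$ for every separated $J$ containing these positions. Each defining relator has at most five letters and lies in one separated set. Hence $u'$ is a $C\varepsilon$-representation.

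It remains to compare $u'$ with $u$. Define an isometry $\iota_J$ on the range of $h$ by
$$(\iota_J\xi)(g)=2^{-1/2}(u(g)\xi,u(g)\xi)\qquad(g\in G_J).$$
Then $\rho(g)\iota_J\approx_\delta\iota_Ju(g)$. By Lemma \ref{spectral}(1),
$$Q_J\approx_\delta\frac12\begin{pmatrix}P_J&P_J\\P_J&P_J\end{pmatrix}.$$
Both sides commute with $\rho(G_J)$, so by Step 3 the estimate survives composition with restriction to $G_{J_0}$. The kernel of $P_J$ is $\pi_J(gx^{-1})\approx_\delta u(g)u(x)^*$. Therefore $W_J\approx_\delta\iota_{J_0}\iota_J^*$, and so $u_s'\approx_\delta\iota_{J_0}u_s\iota_{J_0}^*$. Transporting $u'$ to $M_\infty(N)$ along $\iota_{J_0}$ finishes the proof.
\end{proof}

\section{The test matrices}

We now fix a prime $p\ge54^2$ for which Theorem \ref{stable} holds. From here on, constants may depend on $p$, but never on the input $k$.

\subsection{The construction}

Let $A_k=(\Z/p\Z)[B_k]^{28}$. This is a finite abelian group of row vectors, on which $\Gamma$ acts on the right through \eqref{matrices}. Define permutation matrices on $\ell^2(A_k)$ by
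$$\sigma(g)\delta_b=\delta_{bg^{-1}},\qquad\theta(a)\delta_b=\delta_{a+b}\qquad(g\in\Gamma,\ a,b\in A_k).$$
They satisfy $\sigma(g)^{-1}\theta(a)\sigma(g)=\theta(ag)$. We single out three elements:
\begin{itemize}
\item the generator $g_0=x_{(0,\lm q_0)}(1)\in\Gamma$, which acts trivially on $A_k$;
\item the vector $a_0\in A_k$ with $w_k$ in coordinate $2$ and zeros elsewhere;
\item the vector $z\in A_k$ with $f$ in coordinate $3$ and zeros elsewhere.
\end{itemize}
The vector $z$ is fixed by $\Gamma$. Hence the rational projection $P=1-p^{-1}\sum_{j=0}^{p-1}\theta(jz)$ commutes with $\sigma$ and $\theta$.

Let $\Phi\subset\Gamma$ be a finite set containing $1$, the generators and their inverses, and the values of all prefixes of the defining relators. Put $d=|\Phi|$, and index the free generators of the two tensor factors as $u_g$ and $v_g$, $g\in\Phi$. Consider the following pairs $(Y,Y')$ of unitaries:
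\begin{align}
&\big(\sigma(g)\otimes u_g,\ 1\otimes v_g\big)&&(g\in\Phi),\label{t1}\\
&\big(\sigma(g)\otimes u_gv_{g'},\ \sigma(gg')\otimes u_{gg'}\big)&&(g,g',gg'\in\Phi),\label{t2}\\
&\big(\theta(a_0)\otimes u_{g_0},\ 1\otimes1\big).\label{t3}
\end{align}
Repeat the last pair until the number of pairs is a square $\nu^2$. This number does not depend on $k$. Let $T_k$ be the column with entries $(2\nu)^{-1}(Y+Y')P$. Its coefficients are rational, computable from $k$, and uniformly bounded. In any representation,
\begin{equation}\label{parallelogram}
\|T_k\psi\|^2=\|P\psi\|^2-\frac1{4\nu^2}\sum_{(Y,Y')}\|(Y-Y')P\psi\|^2.
\end{equation}

\begin{thm}\label{tests}
There is a rational $c<1$ such that $\|T_k\|_{\min}=1$ for $k\in\Acc$, $\|T_k\|_{\max}=1$ for $k\notin\Rej$, and $\|T_k\|_{\max}\le c$ for $k\in\Rej$.
\end{thm}

The proof occupies the next two subsections.

\subsection{Inputs that are not rejected}

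Let $Y_k$ and $y$ be as in Lemma \ref{machine}(2). The group $\Gamma$ acts on the right on $V=(\Z/p\Z)[Y_k]^{28}$, which contains $A_k$. Let $\ell(\eta)$ be the coefficient of $y$ in coordinate $0$ of $\eta\in V$. This functional vanishes on $A_k$. It is $\Gamma$-invariant because $y$ is not in the range of any letter.

For $a\in A_k$, let $j(a)$ be the automorphism $\eta\mapsto\eta+\ell(\eta)a$ of $V$. Let $G$ be the group of automorphisms of $V$, acting on the right, generated by these maps and the image of $\Gamma$. Then $j\colon A_k\to G$ is an injective homomorphism, and in $G$ we have
$$g\,j(a)\,g^{-1}=j(ag^{-1}),\qquad g_0=j(a_0).$$
The second identity holds because $\lm q_0$ sends $y$ to $w_k$ and kills the rest of $Y_k$.

On $\ell^2(G)$, put $u_g\delta_x=\delta_{gx}$ and $v_g\delta_x=\delta_{xg}$. These two families commute. The vector
$$\psi=\sum_{a\in A_k}\delta_a\otimes\delta_{j(a)}$$
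satisfies $Y\psi=Y'\psi$ for the pairs \eqref{t1} and \eqref{t3}, by the two identities above. The same equation for \eqref{t2} follows from \eqref{t1}, since $g\mapsto\sigma(g)\otimes u_g$ is multiplicative. Finally, $P\psi\ne0$ because $j$ is injective.

By \eqref{parallelogram}, $\|T_k\|_{\max}=1$. If $k\in\Acc$, then $G$ is finite. The representation is then finite-dimensional, so $\|T_k\|_{\min}=1$.

\subsection{Rejected inputs}

Let $k\in\Rej$. Suppose that the $u_g$ and $v_g$ act as commuting families of unitaries on a Hilbert space. Let $\psi=P\psi$ be a unit vector with $\|(Y-Y')\psi\|\le\delta\le1$ for all pairs. By \eqref{parallelogram}, it suffices to bound $\delta$ from below independently of $k$. Put $\varepsilon=\delta^{1/4}$.

\smallskip
\emph{Passing to a trace.} From \eqref{t1} and \eqref{t2},
\begin{equation}\label{mult}
\|(1\otimes(u_gu_{g'}-u_{gg'}))\psi\|\le2\delta\qquad(g,g',gg'\in\Phi).
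\end{equation}
Let $\Omega$ be the set of characters $\chi$ of $A_k$ with $\chi(z)\ne1$. The range of $P$ has an orthonormal basis $(b_\chi)_{\chi\in\Omega}$ with
$$\theta(a)b_\chi=\chi(a)b_\chi,\qquad\sigma(g)b_\chi=b_{g\chi},$$
where $(g\chi)(a)=\chi(ag)$. We identify this range with $\ell^2(\Omega)$ and write $\psi=\sum_\chi b_\chi\otimes\psi_\chi$. Let $M$ be the von Neumann algebra generated by the $u_g$, and let $\varphi_\chi\in M_*^+$ be the vector functional of $\psi_\chi$.

By \eqref{t1}, $\sum_\chi\|u_g\psi_\chi-v_g\psi_{g\chi}\|^2\le\delta^2$. Since $v_g$ is a unitary in $M'$, it follows that $\sum_\chi\|u_g\varphi_\chi u_g^*-\varphi_{g\chi}\|\le2\delta$.

Now apply Fact \ref{core}. In $B(\ell^2(\Omega))\otimes\widetilde M$, with the trace $\operatorname{Tr}\otimes\tau$, put
$$p_\chi=e_{\chi\chi}\otimes e_{\varphi_\chi},\qquad h=\sum_\chi p_\chi,\qquad U_g=\sigma(g)\otimes u_g.$$
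The projection $h$ has trace $1$. Fact \ref{core} and the Cauchy--Schwarz inequality give
\begin{equation}\label{cov}
\|U_ghU_g^*-h\|_2^2=\sum_\chi\|U_gp_\chi U_g^*-p_{g\chi}\|_2^2\le C\varepsilon^2.
\end{equation}
We have $\|xe_{\varphi_\chi}\|_2=\|x\psi_\chi\|$ for $x\in M$. Since $\sigma(g_0)=1$, it follows from \eqref{mult} and \eqref{t3} that
\begin{equation}\label{anchor}
\|(U_gU_{g'}-U_{gg'})h\|_2\le2\delta,\qquad\sum_\chi\|(\chi(a_0)U_{g_0}-1)p_\chi\|_2^2\le\delta^2.
\end{equation}

\smallskip
\emph{Passing to a representation.} Let $N$ be the corner with unit $h$. By \eqref{cov}, there are unitaries $\tilde u_g\in N$ with $\tilde u_g\approx_\varepsilon U_gh$. By \eqref{anchor}, $\tilde u_g\tilde u_{g'}\approx_\varepsilon\tilde u_{gg'}$ whenever $g,g',gg'\in\Phi$. By the choice of $\Phi$, they define a $C\varepsilon$-representation of $\Gamma$.

Apply Theorem \ref{stable}, and extend the resulting representation trivially on the complement of its unit. We obtain a homomorphism $\pi$ from $\Gamma$ to the unitary group of $\mathcal N=N\bar\otimes B(\ell^2)$ such that, for each generator $s$,
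\begin{equation}\label{close}
\sum_\chi\|(\pi(s)-\tilde u_s)p_\chi\|_2^2=\|(\pi(s)-\tilde u_s)h\|_2^2\le C\varepsilon^2.
\end{equation}

On $\ell^2(\Omega)\otimes L^2(\mathcal N)$, consider the unit vector $\xi=\sum_\chi b_\chi\otimes p_\chi$ and the unitaries
$$\Lambda(g)=\sigma(g)\otimes\Ad\pi(g),\qquad\Theta=\theta(a_0)\otimes\pi(g_0),$$
where in $\Theta$ the second factor acts by left multiplication. By \eqref{cov}, \eqref{anchor}, and \eqref{close}, the vector $\xi$ is moved by at most $C\varepsilon$ by $\Theta$ and by $\Lambda(s)$ for each generator $s$. Now $\Lambda$ is a unitary representation of $\Gamma$. By property (T), $\xi$ is within $C\varepsilon$ of an invariant vector. Consequently
\begin{equation}\label{uniform}
\|\Lambda(\gamma)^{-1}\Theta\Lambda(\gamma)\xi-\xi\|\le C\varepsilon\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

\smallskip
\emph{Using the computation.} By Lemma \ref{machine}(1), we can choose $L$ such that $q_0w_k\pad^L=0$ in $S$ and the word $w=w_k\pad^L\rmk$ has length $1$ modulo $28$. Put $\gamma=x_{(2,w)}(1)$. By Lemma \ref{steinberg},
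$$[g_0,\gamma]=x_{(0,\lm q_0w)}(1)=1.$$
On the other hand, $w_k\cdot w=f$ in $B_k$, so $a_0\gamma=a_0+z$. Hence
$$\Lambda(\gamma)^{-1}\Theta\Lambda(\gamma)=\theta(a_0+z)\otimes\pi(g_0)=(\theta(z)\otimes1)\Theta.$$
By \eqref{uniform}, $\|(\theta(z)\otimes1)\xi-\xi\|\le C\varepsilon$. But $\chi(z)$ is a nontrivial $p^{\text{th}}$ root of unity for every $\chi\in\Omega$. Thus $|1-e^{2\pi i/p}|\le C\delta^{1/4}$, which is the required lower bound. This proves Theorem \ref{tests}.\qed

\section{Applications to tensor products}

\subsection{Computable presentations}

The first theorem of the introduction is a special case of the following, since $C^*(\F_\infty)\subseteq C^*(\F_n)$ for $n\ge2$.

\begin{thm}\label{main}
Let $A$ and $B$ be \cstar-algebras that contain $C^*(\F_\infty)$ locally. For each $K\ge1$ there is a finite-dimensional subspace $\mathcal E\subset A\odot B$ with the following property. For no \cstar-norm $\alpha$ does $\mathcal E\subset A\otimes_\alpha B$ have a $K$-embedding into a \cstar-algebra with a computable presentation.
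\end{thm}

\begin{proof}
Fix $c'$ with $c<c'<1$. By hypothesis, the span of $u_0,\dots,u_d$ admits complete contractions into $A$ and into $B$ that are bounded below by $\sqrt{c'}$ at every matrix level. Let $a_i\in A$ and $b_i\in B$ be the images of $u_i$, and put
$$T'_k=\sum_{i,j}c_{k,i,j}\otimes a_i\otimes b_j.$$
For every \cstar-norm $\alpha$, we have
$$c'\|T_k\|_{\min}\le\|T_k'\|_\alpha\le\|T_k\|_{\max}.$$
The first inequality holds because completely bounded maps tensorize for the minimal norm. For the second, represent $A$ and $B$ in commuting von Neumann algebras. By the Russo--Dye theorem, it suffices to bound the norm when the contractions $a_i,b_j$ are replaced by unitaries of these algebras. Multiplying on the left by $a_0^*b_0^*$ then gives the image of $T_k$ in a representation.

Choose $m$ with $Kc^{2m}<(c')^{2m}$, and expand
$$R_k=((T_k')^*T_k')^m=\sum_{l=1}^r d_{k,l}\otimes e_l.$$
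Here $e_1,\dots,e_r\in A\odot B$ are monomials that do not depend on $k$. The $d_{k,l}$ are rational matrices, computable from $k$ and uniformly bounded. Let $\mathcal E$ be the span of the $e_l$.

Suppose that $\phi$ is a $K$-embedding of $\mathcal E$ into a \cstar-algebra with a computable presentation. Then $\|\phi(R_k)\|\ge(c')^{2m}$ for $k\in\Acc$, while $\|\phi(R_k)\|\le Kc^{2m}$ for $k\in\Rej$. Replace the finitely many elements $\phi(e_l)$ by nearby generated points. Since the $d_{k,l}$ are uniformly bounded, this changes all the norms $\|\phi(R_k)\|$ by as little as we like. By \eqref{matrixnorm}, the new norms are computable from $k$. This gives a computable set separating $\Acc$ from $\Rej$, a contradiction.
\end{proof}

\begin{cor}
Let $A$ and $B$ be separable unital \cstar-algebras with the LLP and let $\alpha$ be a \cstar-norm on $A\odot B$. Then $A\otimes_\alpha B$ is locally computable if and only if $A$ or $B$ is nuclear.
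\end{cor}

\begin{proof}
By \cite[Theorem A.cb]{RoyDay}, every separable unital nonnuclear \cstar-algebra with the LLP contains $C^*(\F_\infty)$ locally. So if neither factor is nuclear, Theorem \ref{main} applies. If one factor is nuclear, then the tensor product has the LLP (see \cite[Theorem D]{RoyDay}). It is therefore contained locally in $C^*(\F_\infty)$, which has a computable presentation.
\end{proof}

For the extreme norms, one-sided approximations are already impossible. We use the following observation.

\begin{lemma}\label{onesided}
No c.e.\ set contains $\{k:\|T_k\|_{\min}\le c\}$ and is disjoint from $\Acc$.
\end{lemma}

\begin{proof}
Suppose that $V$ is such a set. The set $U=\{k:\|T_k\|_{\min}>c\}$ is c.e.\ and disjoint from $\Rej$, and $U\cup V=\mathbb N$. Enumerate $U$ and $V$ simultaneously. The set of those $k$ that appear first in $U$ is computable, contains $\Acc$, and misses $\Rej$.
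\end{proof}

\begin{cor}
Let $2\le n\le\infty$, and put $D_\alpha=C^*(\F_n)\otimes_\alpha C^*(\F_n)$.
\begin{enumerate}
\item An oracle computes a presentation of $D_{\max}$ if and only if it computes the halting problem.
\item $D_{\max}$ does not embed locally, with any constant, into a \cstar-algebra with a lower c.e.\ presentation. In particular, it does not embed locally into $D_{\min}$.
\item $D_{\min}$ does not embed locally, with any constant, into a \cstar-algebra with a c.e.\ presentation. In particular, it does not embed locally into $D_{\max}$, or into $C^*(G)$ for any finitely presented group $G$.
\end{enumerate}
\end{cor}

\begin{proof}
An embedding of $\F_d$ in $\F_n$ preserves both tensor norms, so we may take $T'_k=T_k$ in the proof of Theorem \ref{main}. Choose $m$ with $Kc^{2m}<1/4$. Given a $K$-embedding $\phi$ into a presented algebra, that proof yields a computable sequence of matrices $R_k'$ of generated points with $\|R'_k-\phi(R_k)\|<1/4$.

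For the maximal norm, $\|R'_k\|>3/4$ if $k\notin\Rej$ and $\|R'_k\|<1/2$ if $k\in\Rej$. Thus any oracle computing the presentation computes $\Rej$, which is Turing equivalent to the halting problem. Conversely, the halting problem computes the standard presentation, since that presentation is c.e. This proves (1). A lower c.e.\ presentation would make the complement of $\Rej$ c.e., which proves (2).

For the minimal norm, a c.e.\ presentation would make $\{k:\|R_k'\|<1/2\}$ a c.e.\ set, contrary to Lemma \ref{onesided}.
\end{proof}

\subsection{Definability}

As in \cite{GS}, for tuples $\vec a,\vec b$ of length $r$ in the unit ball of $A$, put $P^\alpha_r(\vec a,\vec b)=\|\sum_ia_i\otimes b_i\|_{A\otimes_\alpha A}$.

\begin{cor}\label{definability}
There is $r$ such that the following holds in $A=C^*(\F_n)$, $2\le n\le\infty$. No universal formula is uniformly within $1$ of $P_r^{\max}$, and no existential formula is uniformly within $1$ of $P_r^{\min}$. This remains true if parameters from $A$ are allowed.
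\end{cor}

\begin{proof}
We first absorb the matrix coefficients into one factor. Write $T_k=\sum_{j=0}^dx_{k,j}\otimes v_j$ with $x_{k,j}\in M_m(C^*(\F_d))$, where $m$ depends on $k$. Take further free generators $s_1,s_1',\dots,s_m,s_m'$ of $\F_\infty$, and put
$$t_i=\tfrac12(s_i+s_i'),\qquad t_i'=t_i\max\Big(1,\sum_lt_l^*t_l\Big)^{-1/2},\qquad y_{k,j}=\sum_{i,l}(t'_i)^*(x_{k,j})_{il}\,t_l'.$$
The column $(t_i')$ is a contraction, so $\|\sum_jy_{k,j}\otimes v_j\|_\alpha\le\|T_k\|_\alpha$ for $\alpha\in\{\min,\max\}$. Each matrix unit $e_{1i}$ is an average of two unitaries. Hence there is a $*$-homomorphism $C^*(\F_\infty)\to M_m(C^*(\F_d))$ that sends $t_i$ to $e_{1i}\otimes1$ and $y_{k,j}$ to $x_{k,j}$. This gives the reverse inequality.

Embed $\F_\infty$ computably in $\F_n$. The $y_{k,j}$ can then be effectively approximated by generated points of the standard presentation of $A$, and their norms are bounded by an integer $K$. Choose an integer $L$ with $L(1-c)>4$. Repeat each pair $(y_{k,j}/K,v_j)$ exactly $KL$ times. We obtain tuples of the fixed length $r=(d+1)KL$ at which $P_r^\alpha$ takes the value $L\|T_k\|_\alpha$.

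Suppose that a formula as in the statement exists. After increasing the error to $3/2$, we may assume that its connectives are computable and its parameters are generated points. Let $\varphi_k$ be its value at the $k^{\text{th}}$ tuple. The presentation of $A$ is computable, so $\varphi_k$ can be approximated effectively from below if the formula is universal, and from above if it is existential.

In the first case, $\{k:\varphi_k>L-2\}$ is c.e.\ and equals the complement of $\Rej$, which is impossible. In the second case, $\{k:\varphi_k<L-2\}$ contradicts Lemma \ref{onesided}.
\end{proof}

Our argument needs two commuting free groups, so it does not apply to $\mathrm{SL}_3(\Z)$. For that group, even the question from \cite{FNT} about the standard presentation remains open.

\begin{question}
Is $C^*(\mathrm{SL}_3(\Z))$ locally computable?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bennett} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

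\bibitem{Connes} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{DOT} M. De Chiffre, N. Ozawa, and A. Thom, \emph{Operator algebraic approach to inverse and stability theorems for amenable groups}, Mathematika \textbf{65} (2019), 98--118.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, Proceedings of STOC 2016.

\bibitem{FNT} T. Fritz, T. Netzer, and A. Thom, \emph{Can you compute the operator norm?}, Proc. Amer. Math. Soc. \textbf{142} (2014), 4265--4276.

\bibitem{Garland} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. \textbf{97} (1973), 375--423.

\bibitem{GS} I. Goldbring and T. Sinclair, \emph{On definability of \cstar-tensor norms}, arXiv preprint, September 2025.

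\bibitem{GH} W. T. Gowers and O. Hatami, \emph{Inverse and stability theorems for approximate representations of finite groups}, Sb. Math. \textbf{208} (2017), 1784--1817.

\bibitem{Ioana} A. Ioana, \emph{Failure of the local lifting property for $C^*(\F_2\times\F_2)$}, arXiv:2611.36797.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{MIP$^*$=RE}, arXiv:2001.04383.

\bibitem{JP} M. Junge and G. Pisier, \emph{Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$}, Geom. Funct. Anal. \textbf{5} (1995), 329--363.

\bibitem{KO} T. Kaufman and I. Oppenheim, \emph{Coboundary and cosystolic expansion from strong symmetry}, arXiv:1907.01259.

\bibitem{KM} S. Krsti\'c and J. McCool, \emph{Presenting $\mathrm{GL}_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

\bibitem{Lin} J. Lin, \emph{MIP$^{co}$=coRE}, preprint, 2025.

\bibitem{Ma} Y. Ma, \emph{Failure of the local lifting property for the product of two free groups}, arXiv:2612.03988.

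\bibitem{MS} A. Marrakchi and M. de la Salle, \emph{Almost synchronous correlations and Tomita--Takesaki theory}, arXiv:2307.08129.

\bibitem{RoyLLP} J. Roydor, \emph{$C^*(\F_2\times\F_2)$ fails the local lifting property}, arXiv:2611.31147.

\bibitem{RoyLoc} J. Roydor, \emph{On local embeddability into $C^*(\F_\infty)$}, arXiv:2611.32364.

\bibitem{RoyDay} J. Roydor, \emph{Von Neumann--Day type theorems for \cstar-algebras with the local lifting property}, arXiv:2612.47166.

\bibitem{Slofstra} W. Slofstra, \emph{Tsirelson's problem and an embedding theorem for groups arising from non-local games}, J. Amer. Math. Soc. \textbf{33} (2020), 1--56.

\bibitem{NoComp} \emph{MIP$^*$=RE and MIP$^*_0=\Pi^0_2$ without recursive compression}, arXiv:2612.47651.

\bibitem{LIN} \emph{LIN-MIP$^*$=RE}, arXiv:2612.47621.

\end{thebibliography}

\end{document}
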